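\documentclass[10pt,conference]{IEEEtran}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\def\cX{{\cal X}}
\def\cY{{\cal Y}}
\def\cH{{\cal H}}
\def\cG{{\cal G}}
\def\cF{{\cal F}}
\def\R{\mathbb{R}}
\def\wh#1{\widehat{#1}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Ldim}{Ldim}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\TV}{TV}

\begin{document}

\title{Private Learning with Sample Complexity\\ Linear in the Littlestone Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A concept class is learnable under $(\eps,\delta)$-differential privacy exactly when its Littlestone dimension $d$ is finite, but earlier bounds on the worst-case sample size leave a gap between $d$ and $d^5$. We close this gap: for polynomially small $\delta$, the worst-case sample complexity of learning to error $\alpha$ is $\Theta(d\log(1/\delta)/\alpha\eps)$. The learner draws a hypothesis from a variable-rate codebook according to a loss--rate Lagrangian. Combined with a random database and minimum-distance estimation, the same scheme privately identifies a density from any family whose Yatracos class has Vapnik--Chervonenkis dimension $V$, with a number of samples nearly linear in $V$. Three examples illustrate the results.
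\end{abstract}

\section{Introduction}

A learning algorithm is differentially private if no single record has much influence on the distribution of its output \cite{DMNS06}. Since a good learner should depend on the population rather than on individuals, one may hope that privacy costs few extra samples. For a finite concept class $\cH$, Kasiviswanathan et al.\ \cite{KLNRS11} showed that the exponential mechanism \cite{MT07} learns privately from a number of samples proportional to $\log|\cH|$.

For general classes, Alon, Bun, Livni, Malliaris and Moran \cite{ABLMM22} proved that private learning is possible if and only if the Littlestone dimension $d$ is finite. Their upper bound was doubly exponential in $d$. Ghazi, Golowich, Kumar and Manurangsi \cite{GGKM21} reduced the dependence to $d^6$, and Lyu \cite{Lyu25} to $d^5$, up to logarithmic factors. The latter is the best general bound known to us, while the worst-case lower bound is linear in $d$.

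In this paper we show that the correct exponent is one. At constant confidence, $O\big((d/\alpha\eps)\log(d/\alpha\eps\delta)\big)$ samples suffice in the realizable case, and the agnostic case adds only the nonprivate sample complexity. On finite domains the learner is proper. A lower bound shows that, for polynomially small $\delta$, the realizable bound is optimal up to a constant factor.

Our mechanism resembles Raginsky's scheme for joint lossy coding and source identification \cite{Rag07}. Faced with an unbounded parameter space, he uses an infinite codebook, charges each codeword for its length, and controls a Lagrangian of distortion and rate. The source is identified by matching a minimum-distance estimate against a random database. We give each hypothesis a rate between $0$ and $2d$ and run the exponential mechanism on the resulting Lagrangian. The new ingredient is a stability property: if each dataset selects a codebook of \emph{minimum Kraft sum}, then the codebooks of neighboring datasets agree except on codewords of negligible total probability.

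The database and the minimum-distance estimate carry the result over to density estimation. Private estimators are known for families with finite or locally small covers \cite{BKSW19}. Mixtures can lack such covers \cite{AAL21} and have been treated by separate methods \cite{AAL21,AMN24}. Afzali et al.\ \cite{Afz26} recently announced that all learnable distribution classes are privately learnable; we know that work only by this claim and make no comparison with its sample sizes. We prove a bound for every family of finite Vapnik--Chervonenkis (VC) dimension that is, in the worst case, optimal up to logarithms.

All our results concern sample size, not running time. We do not address the separate question of whether every class can be learned with a number of samples polynomial in its VC dimension and in $\log^* d$.

\section{Preliminaries}

Two datasets $x,x'$ of $n$ records are \emph{neighbors} if they differ in one record. A randomized map ${\cal M}$ is \emph{$(\eps,\delta)$-private} if
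$$
\Pr\{{\cal M}(x)\in E\}\le e^\eps\Pr\{{\cal M}(x')\in E\}+\delta
$$
for all neighbors $x,x'$ and all events $E$. Processing the output without further access to the data preserves privacy. Throughout, $\eps\in(0,1]$ and $\alpha,\beta,\delta\in(0,1/2]$, logarithms are natural, and $c$ denotes a sufficiently large universal constant whose value may change between occurrences.

Let $\cX$ be a countable set and $\cH\subseteq\{0,1\}^\cX$. The \emph{Littlestone dimension} \cite{Lit88} is defined recursively. The empty class has dimension $-1$, and a nonempty class has dimension at least $0$. For $j\ge0$, we have $\Ldim(\cH)\ge j+1$ if and only if, for some $z\in\cX$, both classes $\{h\in\cH:h(z)=y\}$, $y=0,1$, have dimension at least $j$. It equals the optimal mistake bound in online prediction and is at least the VC dimension.

A \emph{pattern} $K$ is a $\{0,1\}$-valued function on a finite set $\dom K\subseteq\cX$, whose size we denote by $|K|$. We write $K\subset h$ if $h$ extends $K$, and $K+(z,y)$ for the extension of $K$ by the label $y$ at a point $z\notin\dom K$. Put $\ell(K)=\Ldim\{h\in\cH:K\subset h\}$, and call $K$ \emph{realizable} if $\ell(K)\ge0$. Extending a pattern cannot increase $\ell$. For realizable $K$ and $z\notin\dom K$, the definition gives
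\begin{equation}
\min_{y\in\{0,1\}}\ell(K+(z,y))\le\ell(K)-1.
\label{eq:split}
\end{equation}

Suppose that $d=\Ldim(\cH)$ is finite. The \emph{rate} of a realizable pattern is
$$
r(K)=2\big(d-\ell(K)\big)-|K|.
$$
Thus adding a point that lowers $\ell$ raises the rate by at least one. A pattern is \emph{short} if it is realizable and $r(K)\ge0$. Short patterns have $|K|\le2d$, and the empty pattern is short with rate $0$.

Fix an integer $M\ge2d+1$. Let $\cG\supseteq\cH$ consist of all $g\in\{0,1\}^\cX$ such that every pattern $K\subset g$ with $|K|\le M$ is realizable. Write $\cG_K=\{g\in\cG:K\subset g\}$. The rate of $g\in\cG$ is
$$
R(g)=\max\{r(K):K\subset g\text{ realizable}\}\in\{0,\ldots,2d\}.
$$

We shall use two VC inequalities \cite{DL01,BBL05}. Let $P_n$ be the empirical distribution of $n$ i.i.d.\ draws from $P$, and consider a countable class of sets with VC dimension at most $v$, where $v\ge1$. Each of the following holds with probability at least $1-\beta$, simultaneously for all sets $A$ in the class:
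\begin{align}
|P_n(A)-P(A)|&\le c\sqrt{(v+\log(1/\beta))/n},\label{eq:vc}\\
|P_n(A)-P(A)|&\le\sqrt{u\max\{P_n(A),P(A)\}},\label{eq:rel}
\end{align}
where $u=4\big(v\log(2n+1)+\log(8/\beta)\big)/n$.

\section{The results}

We begin with a general selection problem. Each dataset $x$ defines a loss $L_x:\cG\to[0,\infty)$, and we wish to release an element of $\cG$ with small loss. The class $\cH$ and the integer $M$ do not depend on $x$. The first condition bounds the richness of the class.

\noindent{\em Condition 1.} $1\le d=\Ldim(\cH)<\infty$ and $M\ge2d+1$.

The second limits the influence of a record on the loss.

\noindent{\em Condition 2.} $|L_x(g)-L_{x'}(g)|\le1$ for all $g\in\cG$ and all neighbors $x,x'$.

The third says that a few values of a hypothesis certify that its loss is large.

\noindent{\em Condition 3.} For each $x$ and $g\in\cG$ there is a set $W_x(g)\subseteq\cX$ of at most $M$ points such that $L_x(h)\ge L_x(g)$ for every $h\in\cG$ agreeing with $g$ on $W_x(g)$.

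\begin{theorem}\label{thm:main}
Under Conditions 1--3, put $B=100M/\delta$. There is an $(\eps,\delta)$-private mechanism with output $\wh g\in\cG$ such that, for every dataset $x$, every $h\in\cG$, every short pattern $K$ and every $t\ge0$,
\begin{multline}
\Pr\{K\subset\wh g,\ L_x(\wh g)\ge L_x(h)+t\}\\
\le4B^{R(h)-r(K)}e^{-\eps t/2}.
\label{eq:local}
\end{multline}
In particular, $\Pr\{L_x(\wh g)\ge L_x(h)+t\}\le4B^{2d}e^{-\eps t/2}$.
\end{theorem}

The last bound is the guarantee that the exponential mechanism would give for a class of only $4B^{2d}$ hypotheses. Taking the loss to be the number of misclassified records yields our main result. For a distribution $P$ on $\cX\times\{0,1\}$, let $\err(h)=P\{(z,y):h(z)\ne y\}$.

\begin{corollary}\label{cor:pac}
Let $\cH$ have finite Littlestone dimension $d\ge1$ and VC dimension $v$, and let
\begin{equation}
n\ge c\,\frac{v+\log(1/\beta)}{\alpha^2}+c\,\frac{d}{\alpha\eps}\log\frac{d}{\alpha\beta\eps\delta}.
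\label{eq:pac}
\end{equation}
There is an $(\eps,\delta)$-private learner which, from $n$ i.i.d.\ samples of any $P$, outputs $\wh h$ with $\err(\wh h)\le\inf_{h\in\cH}\err(h)+\alpha$ with probability at least $1-\beta$. In the realizable case, where some $h\in\cH$ has $\err(h)=0$, the first term in (\ref{eq:pac}) can be omitted. If $\cX$ is finite, we can take $\wh h\in\cH$.
\end{corollary}

Next, let $\cF$ be a family of probability densities with respect to a $\sigma$-finite measure $\mu$ on a Polish space $\cY$. We identify densities with their distributions and write $\TV(P,Q)=\sup_A|P(A)-Q(A)|$. The \emph{pseudo-dimension} of $\cF$ is the VC dimension of the subgraphs $\{(y,s)\in\cY\times\R:s<f(y)\}$, $f\in\cF$. It is at most the VC dimension of the Yatracos class $\{\{f>f'\}:f,f'\in\cF\}$ used in \cite{Rag07}. Indeed, if the subgraphs of $f$ and $f'$ pick out complementary subsets of the points $(y_i,s_i)$, then $\{f>f'\}$ picks out the $y_i$ of the first subset.

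\begin{theorem}\label{thm:dens}
Let $\cF$ have pseudo-dimension at most $V$, where $V\ge1$. Let $\zeta\in(0,1]$ and
\begin{align*}
m&=\left\lceil c\,\frac{V\log(V/\zeta\alpha)+\log(1/\beta)}{\zeta\alpha}\right\rceil,\\
n&\ge c\,\frac{V+\log(1/\beta)}{\alpha^2}+c\,\frac{m}{\zeta\eps}\log\frac m\delta.
\end{align*}
There is an $(\eps,\delta)$-private estimator $\wh f\in\cF$ which, from $n$ i.i.d.\ samples of any distribution $P$ on $\cY$, satisfies
$$
\TV(P,\wh f)\le(3+\zeta)\inf_{f\in\cF}\TV(P,f)+\alpha
$$
with probability at least $1-\beta$.
\end{theorem}

For fixed $\zeta$ and $\beta$, the sample size is $V/\alpha^2+V\log(1/\delta)/\alpha\eps$, up to factors logarithmic in $V/\alpha$. The nonprivate terms $v/\alpha^2$ and $V/\alpha^2$ are the classical worst-case rates. The privacy terms are needed as well, even by improper learners.

\begin{theorem}\label{thm:low}
For every integer $k\ge1$, $\alpha\le1/8$ and $\delta<\eps/7$, there are a concept class of Littlestone dimension at most $2k$ and a family of densities of pseudo-dimension at most $k$, both on finite domains, with the following property. Any $(\eps,\delta)$-private algorithm that learns either one in the realizable case, to error $\alpha$ with probability at least $1/2$, needs
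$$
n\ge\frac{k}{160\,\alpha\eps}\log\frac{\eps}{7\delta}.
$$
\end{theorem}

Consequently, for $d\ge2$ and $\delta\le(\alpha\beta\eps/7d)^2$, the worst-case realizable sample complexity over classes of Littlestone dimension at most $d$ is
$$
\Theta\left(\frac{d\log(1/\delta)}{\alpha\eps}\right).
$$

\section{The proof of Theorem~\ref{thm:main}}

\noindent{\em The main idea.} Each dataset selects a finite codebook that represents every hypothesis without increasing its loss or its rate. The danger is a codeword that is used for $x$ but not for a neighbor $x'$. Such a codeword is represented in the codebook of $x'$ by a codeword of strictly smaller rate. If the codebook of $x$ has minimum Kraft sum, an exchange argument bounds the total weight of its codewords that share one representative. A large Lagrange multiplier then makes them negligible in comparison with that representative.

For point functions, the scheme resembles the choosing mechanism of \cite{BNS13}. Step~1 is a variant of the irreducibility idea of \cite{GGKM21}, also used in \cite{Lyu25}. Step~2 uses Littlestone's standard optimal algorithm \cite{Lit88}. Step~3 is analogous to arguments about optimal covers for Hausdorff content \cite{Mat95}.

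\smallskip
\noindent{\em Step 1: cells.} For each $g\in\cG$ fix, independently of the data, a realizable pattern $U_g\subset g$ with $r(U_g)=R(g)$. This pattern is short. We call $\cG_{U_g}$ the \emph{cell} of $g$.

Let $z\notin\dom U_g$. The pattern $U_g+(z,g(z))$ has at most $2d+1\le M$ points, so it is realizable. Its value of $\ell$ equals $\ell(U_g)$, for otherwise its rate would exceed $R(g)$. By (\ref{eq:split}), the opposite extension $U_g^z=U_g+(z,1-g(z))$ has a smaller value of $\ell$. Hence
\begin{equation}
r(U_g^z)\ge R(g)+1\quad\text{if $U_g^z$ is realizable.}
\label{eq:flip}
\end{equation}
This argument also shows that $U_g$ determines $g$, so $\cG$ is countable. Any $h\ne g$ in the cell of $g$ extends some $U_g^z$, which is then realizable because $h\in\cG$. Therefore
\begin{equation}
h\in\cG_{U_g},\ h\ne g\quad\Longrightarrow\quad R(h)\ge R(g)+1.
\label{eq:gap}
\end{equation}

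\smallskip
\noindent{\em Step 2: codebooks with small Kraft sum.} Fix $x$. Say that $g\in\cG$ \emph{represents} $h\in\cG$ if $U_g\subset h$ and $L_x(g)\le L_x(h)$. A \emph{codebook} for a subset of $\cG$ is a finite set $C\subseteq\cG$ containing a representative of each of its elements. Put $b=4M$ and define the \emph{Kraft sum}
$$
\kappa(C)=\sum_{g\in C}b^{-R(g)}.
$$
We claim that, for every short $K$, the set $\cG_K$ has a codebook with
\begin{equation}
\kappa(C)\le2b^{-r(K)}.
\label{eq:kraft}
\end{equation}

We use induction on $\ell(K)$. Extend $K$ to a function $g$ on $\cX$ by choosing, at each $z\notin\dom K$, a label $y$ that maximizes $\ell(K+(z,y))$. By (\ref{eq:split}), the pattern $K^z=K+(z,1-g(z))$ has $\ell(K^z)<\ell(K)$. If it is realizable, it is short and $r(K^z)\ge r(K)+1$.

Define a set $S$ of at most $2M$ points as follows.
\begin{itemize}
\item If $g\notin\cG$, let $S$ be the domain of a nonrealizable pattern of $g$ with at most $M$ points. No element of $\cG$ agrees with $g$ on $S$.
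\item If $g\in\cG$, let $S=\dom U_g\cup W_x(g)$ and put $g$ in the codebook. By Condition~3, it represents every element of $\cG$ that agrees with it on $S$. Also $R(g)\ge r(K)$, since $K\subset g$.
\end{itemize}
In either case, every $h\in\cG_K$ not yet represented extends $K^z$ for some $z\in S\setminus\dom K$. That pattern is realizable, since $h\in\cG$ and $|K^z|\le M$. Add the inductive codebooks for $\cG_{K^z}$, over all $z\in S\setminus\dom K$ with $K^z$ realizable. There are no such $z$ when $\ell(K)=0$, which gives the base case. The Kraft sum is at most
$$
b^{-r(K)}+2M\cdot2b^{-r(K)-1}=2b^{-r(K)},
$$
as claimed.

\smallskip
\noindent{\em Step 3: a minimal codebook is sparse in every cell.} By Step~2 with the empty pattern, $\cG$ has a codebook. Kraft sums are integer multiples of $b^{-2d}$, so their minimum over codebooks for $\cG$ is attained. Let $C_x$ be the first minimizer in a fixed enumeration of the finite subsets of $\cG$. We claim that
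\begin{equation}
\kappa(C_x\cap\cG_K)\le4b^{-r(K)}\quad\text{for every short }K.
\label{eq:sparse}
\end{equation}

Let $E=C_x\cap\cG_K$. Remove $E$ from $C_x$ and add the following codebooks from Step~2: one for $\cG_K$, and one for $\cG_{U_g^z}$ for each $g\in E$ and each $z\in\dom K\setminus\dom U_g$ with $U_g^z$ realizable. The latter patterns are short by (\ref{eq:flip}).

The result is again a codebook for $\cG$. To see this, suppose that $h$ was represented by $g\in E$. If $K\subset h$, then $h$ is represented in the codebook for $\cG_K$. Otherwise $h$ differs from $K$, and hence from $g$, at some $z\in\dom K$. Both $g$ and $h$ extend $U_g$, so $z\notin\dom U_g$ and $U_g^z\subset h$. This pattern is realizable because $h\in\cG$, so $h$ is represented in the codebook for $\cG_{U_g^z}$.

By minimality, the Kraft sum added is at least the Kraft sum removed. Using (\ref{eq:flip}), (\ref{eq:kraft}) and $|K|\le M$, we get
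\begin{align*}
\kappa(E)&\le2b^{-r(K)}+\sum_{g\in E}M\cdot2b^{-R(g)-1}\\
&=2b^{-r(K)}+\tfrac12\kappa(E),
\end{align*}
which proves (\ref{eq:sparse}).

\smallskip
\noindent{\em Step 4: the mechanism.} Put $a=25/\delta$, so that $B=ab$. With the multiplier $\lambda=(2/\eps)\log B$, define
$$
w_x(g)=e^{-\frac\eps2(L_x(g)+\lambda R(g))}=B^{-R(g)}e^{-\eps L_x(g)/2}.
$$
Write $w_x(E)=\sum_{g\in E}w_x(g)$ and $Z_x=w_x(C_x)$. The mechanism outputs $g\in C_x$ with probability $p_x(g)=w_x(g)/Z_x$.

\smallskip
\noindent{\em Step 5: privacy.} Let $x,x'$ be neighbors. Assign to each $h\in C_x\setminus C_{x'}$ a codeword $g\in C_{x'}$ that represents it for the loss $L_{x'}$. Then $h\in\cG_{U_g}$ and $h\ne g$. By (\ref{eq:gap}) and Condition~2,
$$
R(h)\ge R(g)+1,\qquad L_x(h)\ge L_{x'}(g)-1.
$$
Now apply (\ref{eq:sparse}) to $C_x$ with $K=U_g$. The total $w_x$-weight assigned to a given $g$ is at most
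$$
a^{-R(g)-1}\cdot4b^{-R(g)}\cdot e^{-\eps(L_{x'}(g)-1)/2}=\gamma\,w_{x'}(g),
$$
where $\gamma=4e^{\eps/2}/a$. Summing over $g$, and then exchanging $x$ and $x'$, gives
$$
w_x(C_x\setminus C_{x'})\le\gamma Z_{x'},\qquad w_{x'}(C_{x'}\setminus C_x)\le\gamma Z_x.
$$
On $C_x\cap C_{x'}$ the two weights differ by a factor of at most $e^{\eps/2}$. Hence $Z_{x'}\le(e^{\eps/2}+\gamma)Z_x$, and for every $E\subseteq\cG$,
\begin{align*}
p_x(E)&\le\big(e^{\eps/2}p_{x'}(E)+\gamma\big)Z_{x'}/Z_x\\
&\le e^\eps p_{x'}(E)+2e^{\eps/2}\gamma+\gamma^2.
\end{align*}
The last two terms sum to $e^\eps(8/a+16/a^2)\le\delta$. The mechanism is therefore $(\eps,\delta)$-private.

\smallskip
\noindent{\em Step 6: performance.} Any $h\in\cG$ has a representative in $C_x$. Its loss is at most $L_x(h)$, and by (\ref{eq:gap}) its rate is at most $R(h)$. Thus $Z_x\ge w_x(h)$. Every $g\in\cG_K$ has $R(g)\ge r(K)$, so (\ref{eq:sparse}) gives
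$$
\sum_{g\in C_x\cap\cG_K}B^{-R(g)}\le4B^{-r(K)}.
$$
The codewords in the event in (\ref{eq:local}) therefore have total weight at most $4B^{-r(K)}e^{-\eps(L_x(h)+t)/2}$. Dividing by $w_x(h)$ proves (\ref{eq:local}). The last assertion follows by taking $K$ empty and using $R(h)\le2d$.\hfill$\square$

\section{The proof of Corollary~\ref{cor:pac}}

\noindent{\em Step 1: empirical error.} Take $M=\lceil c_0dn^2/\beta^2\rceil$, where $c_0\ge3$ is a universal constant large enough for Step~3. Let $L_x(g)$ count the records misclassified by $g$. Conditions 1--3 hold, with $W_x(g)$ the set of sample points. Apply Theorem~\ref{thm:main} with $h$ an empirical minimizer in $\cH$. With probability at least $1-\beta/3$,
$$
L_x(\wh g)-\min_{h\in\cH}L_x(h)\le\frac2\eps\Big(2d\log B+\log\frac{12}\beta\Big)\le\frac{\alpha n}4.
$$
The last inequality follows from the second term in (\ref{eq:pac}), because $\log B=O(\log(dn/\beta\delta))$.

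\smallskip
\noindent{\em Step 2: generalization.} The classes $\cG$ and $\cH$ have the same restrictions to sets of at most $M$ points, and $M\ge v+1$. Hence $\cG$, and its class of error sets, have VC dimension $v$. By (\ref{eq:vc}), with probability at least $1-\beta/3$ all empirical errors over $\cG$ are within $\alpha/4$ of the true errors. So $\wh h=\wh g$ has the required accuracy.

In the realizable case use (\ref{eq:rel}) instead. It bounds every true error by twice the empirical error plus $u$. The empirical error of $\wh g$ is at most $\alpha/4$, and the second term in (\ref{eq:pac}) already ensures $u\le\alpha/2$.

\smallskip
\noindent{\em Step 3: a proper output.} Let $\cX$ be finite, let $g\in\cG$, and put $\sigma=\beta/3n$. The sets $\{h\ne g\}$, $h\in\cH$, have VC dimension $v\le d$. By the net theorem \cite{HW87}, for every distribution $\nu$ on $\cX$ there is a set of $O((d/\sigma)\log(1/\sigma))$ points meeting each of these sets that has $\nu$-measure above $\sigma$. This size is at most $M$, so some $h\in\cH$ agrees with $g$ on the net. For that $h$ we have $\nu\{h\ne g\}\le\sigma$.

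Von Neumann's minimax theorem now gives a distribution $\pi_g$ on $\cH$ with $\pi_g\{h:h(z)\ne g(z)\}\le\sigma$ for all $z\in\cX$. Output $\wh h\sim\pi_{\wh g}$. This uses no further data, so privacy is preserved. With probability at least $1-\beta/3$, $\wh h$ agrees with $\wh g$ at every sample point. It then has the same empirical error, and Step~2 applies to it.\hfill$\square$

\section{The proof of Theorem~\ref{thm:dens}}

\noindent{\em The main idea.} As in \cite{Rag07}, we describe a minimum-distance estimate by reference to a random database drawn independently of the data. Here the description of a density is the set of database points under its graph, so nearby densities have nearly equal descriptions. (Poisson couplings were used for privacy in \cite{KKMV23}.) Theorem~\ref{thm:main} releases such a set, and the local bound (\ref{eq:local}) charges only for the points of the correct description that are missed.

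Since $L^1(\mu)$ is separable, we may replace $\cF$ by a countable dense subfamily. All choices below are then measurable. Put $\tau=\alpha/13$ and $\xi=\zeta/9$. For the analysis, fix $f_*\in\cF$ with
$$
\eta:=\TV(P,f_*)\le\inf_{f\in\cF}\TV(P,f)+\tau.
$$

\smallskip
\noindent{\em Step 1: the minimum-distance criterion.} We use the following variant of Yatracos' criterion \cite{Yat85,MS08}:
$$
\Delta_x(f)=\sup_{f'\in\cF}\Big(P_n\{f'>f\}-\int_{\{f'>f\}}f\,d\mu\Big)\in[0,1].
$$
The classes $\{\{f>f_*\}:f\in\cF\}$ and $\{\{f<f_*\}:f\in\cF\}$ each have VC dimension at most $V$. For the first, lift a shattered set of points $y_i$ to $(y_i,f_*(y_i))$. For the second, lift it to slightly lower heights and take complements.

By (\ref{eq:vc}), with probability at least $1-\beta/4$ we have $|P_n-P|\le\tau$ on both classes. In that event,
\begin{equation}
\Delta_x(f_*)\le\eta+\tau,\quad\Delta_x(f)\ge\TV(f,f_*)-\eta-\tau
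\label{eq:md}
\end{equation}
for all $f$. The second bound comes from the choice $f'=f_*$.

\smallskip
\noindent{\em Step 2: the database.} Let $\Pi$ be a Poisson process on $\cY\times(0,\infty)$, independent of the data, with intensity $m$ times the product of $\mu$ and Lebesgue measure. It is almost surely a countably infinite set. Define
$$
\Pi_f=\{(y,s)\in\Pi:s<f(y)\},
$$
and put $\Pi_*=\Pi_{f_*}$, $N=|\Pi_*|$ and $D=2m$. The variable $N$ is Poisson with mean $m$, so $m/2\le N\le D$ with probability at least $1-\beta/4$.

Given $N$, the points of $\Pi_*$ are i.i.d.\ and uniform under the graph of $f_*$. Each lies outside the subgraph of $f$ with probability $\int(f_*-f)_+\,d\mu=\TV(f,f_*)$. Let $q(f)=|\Pi_*\setminus\Pi_f|/N$. Apply (\ref{eq:rel}) to these $N$ points with failure probability $\beta/4$. Our choice of $m$ gives $u\le4\xi\tau$, and hence $\sqrt{us}\le\xi s+\tau$ for all $s\ge0$. Thus, for all $f\in\cF$,
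\begin{equation}
\begin{aligned}
(1-\xi)\,q(f)&\le\TV(f,f_*)+\tau,\\
(1-\xi)\TV(f,f_*)&\le q(f)+\tau.
\end{aligned}
\label{eq:db}
\end{equation}

\smallskip
\noindent{\em Step 3: the estimator.} Take $\cX=\Pi$, and let $\cH$ consist of the subsets of $\Pi$ with at most $D$ points, identified with their indicators. A pattern with $j\le D$ ones has $\ell=D-j$. With $M=2D+1$ we therefore have $d=D$, $\cG=\cH$ and $R(g)=|g|$. The all-ones pattern on a set $J$ with $|J|\le D$ is short and has rate $|J|$.

Define
$$
L_x(g)=\max_{\substack{T\subseteq\Pi\setminus g\\|T|\le D}}\ \min_{\substack{f\in\cF:\ g\subseteq\Pi_f\\ \Pi_f\cap T=\emptyset}}\lceil n\Delta_x(f)\rceil,
$$
where an empty minimum equals $2n$. The values are integers in $[0,2n]$, so the maximum is attained. Condition~2 holds because one record changes $n\Delta_x(f)$ by at most one and the constraints do not involve $x$.

For Condition~3 take $W_x(g)=g\cup T$, with $T$ a maximizer. If $h$ agrees with $g$ on this set, then $h\supseteq g$ and $h\cap T=\emptyset$. So $T$ is allowed for $h$, and the corresponding minimum is over a subset of the densities allowed for $g$. Hence $L_x(h)\ge L_x(g)$.

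Obtain $\wh g$ from Theorem~\ref{thm:main}. Output the first $\wh f\in\cF$ with $\wh g\subseteq\Pi_{\wh f}$, or a fixed element of $\cF$ if there is none. This is private for each realization of $\Pi$, and hence also after averaging over $\Pi$.

\smallskip
\noindent{\em Step 4: accuracy.} Assume the events of Steps 1 and 2. The bound on $n$ ensures that
\begin{equation}
\frac{2D}\eps\log(2DB)\le\xi n,\qquad\frac2\eps\log\frac{32}\beta\le\tau n.
\label{eq:n}
\end{equation}
In particular $\tau n\ge1$. The density $f_*$ is allowed in every minimum defining $L_x(\Pi_*)$, so
\begin{equation}
L_x(\Pi_*)\le\min\{n,\ n(\eta+2\tau)\}.
\label{eq:up}
\end{equation}
For any $g\in\cG$, let $j(g)=|\Pi_*\setminus g|$ and choose $T=\Pi_*\setminus g$. Every density $f$ allowed in the minimum then has $q(f)=j(g)/N$. By (\ref{eq:md}) and (\ref{eq:db}),
\begin{equation}
L_x(g)\ge n\big((1-\xi)j(g)/N-\eta-2\tau\big).
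\label{eq:down}
\end{equation}
This also holds if the minimum is empty.

Put $t_j=(2/\eps)\big(j\log(2DB)+\log(32/\beta)\big)$. There are at most $D^j$ sets $J\subseteq\Pi_*$ with $|J|=N-j$. For each of them, apply (\ref{eq:local}) with $h=\Pi_*$, $t=t_j$, and $K$ the all-ones pattern on $J$. The resulting bounds sum to at most
$$
\sum_{j\ge0}D^j\cdot4B^je^{-\eps t_j/2}=\beta/4.
$$
Outside these events, taking $J=\wh g\cap\Pi_*$ and $j=j(\wh g)$ and using (\ref{eq:n}), we get
$$
L_x(\wh g)<L_x(\Pi_*)+t_j\le L_x(\Pi_*)+n(\xi j/N+\tau).
$$
The right side is at most $2n$, so a density with $\wh g\subseteq\Pi_{\wh f}$ exists, and $q(\wh f)\le j/N$. Combining the display with (\ref{eq:up}) and (\ref{eq:down}) gives $(1-2\xi)j/N\le2\eta+5\tau$. By (\ref{eq:db}),
$$
\TV(\wh f,f_*)\le\frac{2\eta+6\tau}{1-3\xi}\le(2+\zeta)\eta+9\tau.
$$
The triangle inequality now yields $\TV(P,\wh f)\le(3+\zeta)\inf_f\TV(P,f)+13\tau$. The four failure probabilities sum to at most $\beta$.\hfill$\square$

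\section{The proof of Theorem~\ref{thm:low}}

We apply the standard group-privacy argument to $k$ independent problems. Fix a prime $p\ge4/\delta$. In both constructions a record equals a fixed dummy value with probability $1-8\alpha$. Otherwise it belongs to one of $k$ disjoint blocks, chosen uniformly. Its distribution within block $i$ is set by a parameter $\theta_i$, and the $\theta_i$ are independent and uniform.

\smallskip
\noindent{\em Step 1: concepts.} Each block is a copy of $\mathbb F_p^2$, and $\theta_i$ is a nonvertical line. The concept is the indicator of the union of the $k$ lines. Two positive examples determine a line, so an online learner needs at most two mistakes per block, and $\Ldim\le2k$. Within a block, the point is uniform on the line or uniform off it, with probability $1/2$ each. Say that a hypothesis \emph{succeeds} on block $i$ if its conditional error there is at most $1/4$.

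Suppose that a fixed hypothesis labels positive a fraction $s_0$ of the block and a fraction $s$ of the line. Its conditional error is
$$
\frac12-\frac{p\,(s-s_0)}{2(p-1)},
$$
so success requires $s-s_0\ge1/4$. The values of a random affine function are uniform and pairwise independent. Hence $s$ has mean $s_0$ and variance at most $1/4p$. By Chebyshev's inequality, an output independent of $\theta_i$ succeeds on block $i$ with probability at most $4/p\le\delta$. On the other hand, a hypothesis with total error at most $\alpha$ succeeds on at least half the blocks.

\smallskip
\noindent{\em Step 2: densities.} Each block has $p$ points, and its mass is placed on the single point $\theta_i$. Every Yatracos set has at most $k$ points, so the pseudo-dimension is at most $k$. An estimate succeeds on block $i$ if $\theta_i$ is its unique most likely point in that block. An output independent of $\theta_i$ succeeds with probability at most $1/p\le\delta$. Each failure contributes at least $8\alpha/k$ to the $L^1$ error. So an estimate within total variation $\alpha$ again succeeds on at least half the blocks.

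\smallskip
\noindent{\em Step 3: the bound.} In either construction, some block $i$ has success probability at least $1/4$. Let $j=\lfloor80\alpha n/k\rfloor$. By Markov's inequality, block $i$ receives more than $j$ records with probability at most $1/10$. Replacing its records by the dummy value produces a dataset independent of $\theta_i$.

Iterating the privacy inequality shows that changing at most $j$ records can raise a probability $s$ to at most $e^{j\eps}(s+j\delta)$. Apply this conditionally on the parameters and the data, and average, to obtain
$$
\tfrac14\le\tfrac1{10}+e^{j\eps}(j+1)\delta.
$$
Since $j+1\le e^{j\eps}/\eps$, it follows that $e^{2j\eps}\ge\eps/7\delta$. Together with $j\le80\alpha n/k$, this proves the theorem.\hfill$\square$

\section{Examples}

We close with three applications. Here $\beta$ and $\zeta$ are fixed, and $\widetilde O$ hides logarithmic factors, including $\log(1/\delta)$.

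\smallskip
\noindent{\bf Algebraic concepts.} Let $\phi:\cX\to\mathbb F^N$ be any map into a vector space over a field, and let $\cH$ consist of the sets $\{z:\theta\cdot\phi(z)=0\}$, $\theta\in\mathbb F^N$. This includes hypersurfaces of bounded degree. Consider the online learner that predicts $1$ exactly when $\phi(z)$ lies in the span of the feature vectors of earlier positive examples. Each mistake enlarges that span, so $\Ldim(\cH)\le N$. Corollary~\ref{cor:pac} gives a private learner with $\widetilde O(N/\alpha\eps)$ samples in the realizable case, whatever the size of the field.

\smallskip
\noindent{\bf Exponential families and autoregressive sources.} Let $f_\theta(y)=\exp(\theta\cdot T(y)-\psi(\theta))$, with $\theta$ in any subset of the natural parameter space in $\R^N$. The Yatracos sets are positivity sets of a vector space of functions of dimension at most $N+1$, so we may take $V=N+1$ \cite{DL01}. Theorem~\ref{thm:dens} requires $\widetilde O(N/\alpha^2+N/\alpha\eps)$ samples, with no bounds on the parameters, the sufficient statistic or the Fisher information. Similarly, suppose each record is a trajectory of a stationary Gaussian autoregression of order $N$ with unit innovation variance. The Yatracos class has VC dimension $O(N)$ \cite{Rag07}, so the same sample size suffices for every trajectory length.

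\smallskip
\noindent{\bf Heavy-tailed mixtures.} Consider mixtures of $k$ Student densities on $\R^N$ with $\nu$ degrees of freedom, where $s=(\nu+N)/2$ is an integer. Weights, locations and positive definite scatter matrices are unrestricted. Each mixture can be written as $\sum_{i=1}^kQ_i(y)^{-s}$ with positive quadratic polynomials $Q_i$. After clearing denominators, membership in its subgraph is a polynomial inequality of degree at most $ks$ in $O(kN^2)$ coefficients. A class defined by one polynomial inequality of degree $t$ in $l$ parameters has VC dimension at most $2l\log_2(4et)$ \cite{Vid03}. Thus $V=O(kN^2\log(2ks))$, and $\widetilde O(kN^2/\alpha^2+kN^2/\alpha\eps)$ samples suffice for private estimation, even when the model is misspecified.

\end{document}
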